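\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\bw}{\mathrm{bw}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\algbox}[2]{\begin{center}\fbox{\begin{minipage}{14cm}
\textsc{#1}\vspace{1mm}\hrule\vspace{1mm}#2\end{minipage}}\end{center}}

\title{Directed Bandwidth and Scheduling with Time Lags\\ via LP Semimetrics and Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \textsc{Directed Bandwidth}: given an acyclic digraph on $n$ vertices, find a topological ordering whose longest arc is as short as possible. The problem has been known to be NP-hard since 1978. Its undirected version has had polylogarithmic approximations since the work of Feige, but those algorithms do not respect the orientation of the arcs, and to our knowledge it has been open whether the directed version admits such a ratio.

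We give a deterministic polynomial-time $O(\log^2 n)$-approximation algorithm. It extends to unit jobs on identical machines with arbitrary minimum and maximum time lags, and to communication delays. We also prove a directed counterpart of Feige's local density theorem: the growth of round-trip balls determines the directed bandwidth up to a factor of $O(\log^3 n)$. Our approach builds on the work of Davies, Kulkarni, Rothvoss, Tarnawski and Zhang on communication delays. An LP provides a time for every job and a semimetric that is dominated by time differences along arcs. We cluster this semimetric at all scales and shift the clusters until no time slot is crowded.
\end{abstract}

\section{Introduction}

Ordering the vertices of a graph so that all edges are short is a classical problem in combinatorial optimization. In \textsc{Directed Bandwidth}, the input is an acyclic digraph $G=(V,E)$ with $n$ vertices. A solution is a topological ordering, that is, a bijection $\pi:V\to[n]$ with $\pi(u)<\pi(v)$ for all $(u,v)\in E$. Its value is $\max_{(u,v)\in E}(\pi(v)-\pi(u))$, and we seek the smallest value. Garey, Graham, Johnson and Knuth~\cite{GGJK78} proved this NP-hard, even on trees, and it is problem GT41 in~\cite{GJ79}. A close relative is \textsc{Digraph Bandwidth}~\cite{JKLSS19}, where the digraph and the ordering are arbitrary and only the arcs that point forward are charged.

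Both are scheduling problems. Think of the vertices as unit jobs on one machine and of an arc $(u,v)$ as saying that $v$ consumes the output of $u$. The directed bandwidth is then the longest time that an output has to be kept. Such limits are known as \emph{maximum time lags}~\cite{BMR88,WLN94}, and they model perishable intermediate products and buffers of bounded depth.

The general model we use has a set $J$ of $n$ unit jobs and $m$ identical machines. A \emph{schedule} is a map $x:J\to\Z$ that takes each value at most $m$ times. For every pair $(u,v)$ in a given list $A$ there is a constraint
\[
x_v-x_u\le b_{uv},\qquad\text{where } b_{uv}\text{ is rational and } |b_{uv}|\ge 1 .
\]
A positive $b_{uv}$ is a maximum lag. A negative $b_{uv}$ is a \emph{minimum lag}, and $b_{uv}=-1$ is the precedence constraint that $v$ runs before $u$.

For undirected graphs, Feige~\cite{Fei00} obtained a polylogarithmic approximation by sorting the vertices according to a random Lipschitz function. Neither his algorithm nor his lower bound carries over. The random function is as likely to decrease along an arc as to increase. Moreover, a directed path with one extra arc from its first to its last vertex has undirected bandwidth $2$ and directed bandwidth $n-1$. The only polynomial-time guarantee that we know of for the directed problem concerns dense instances~\cite{KWZ97}.

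\subsection{Our Contributions}

Our main result shows that a polylogarithmic ratio is possible.

\begin{theorem}\label{thm:main}
\textsc{Directed Bandwidth} and \textsc{Digraph Bandwidth} have deterministic polynomial-time $O(\log^2 n)$-approximation algorithms.
\end{theorem}

It follows from a statement about arbitrary time lags.

\begin{theorem}\label{thm:lags}
There is a deterministic polynomial-time algorithm that, given an instance with time lags and $\varepsilon\in(0,1]$, either correctly reports that the instance is infeasible or finds a positive integer $s=O(\varepsilon^{-1}\log^2 n)$ and a schedule with
\[
x_v-x_u\le s\cdot\big(b_{uv}+\varepsilon|b_{uv}|\big)\qquad\text{for all }(u,v)\in A .
\]
\end{theorem}

In other words, machines that are $s$ times faster can meet every lag up to a factor $1\pm\varepsilon$. Alternatively, for $\varepsilon=\frac12$ and the original machines, all minimum lags are met and all maximum lags are exceeded by a factor of at most $O(\log^2 n)$. Some slack is necessary: for $\varepsilon=0$, even $s=n^{1/2-\delta}$ is NP-hard to achieve (Proposition~\ref{prop:hard}).

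The method also identifies the combinatorial obstruction to small directed bandwidth. For an acyclic digraph $G$, let $\rho(u,v)$ be the cost of a cheapest walk from $u$ to $v$, where following an arc costs $1$ and traversing it backwards is free. The \emph{round-trip density} of $G$ is
\begin{equation}\label{eq:rd}
\rd(G):=\max_{v\in V,\;R\ge1}\frac{|\{u:\rho(u,v)+\rho(v,u)\le R\}|-1}{R}.
\end{equation}

\begin{theorem}\label{thm:density}
The directed bandwidth of an acyclic digraph $G$ with at least one arc lies between $\frac12\rd(G)$ and $O(\log^3 n)\cdot\rd(G)$.
\end{theorem}

Finally, maximum lags can be combined with \emph{communication delays}. Here we are given a partial order $\prec$ and an integer $c\ge1$. If $u\prec v$, then $x_v\ge x_u+1$ is required, and $x_v\ge x_u+1+c$ if the two jobs run on different machines.

\begin{theorem}\label{thm:delays}
For unit jobs on $m$ machines with precedence constraints, communication delay $c$ and maximum lags $b_{uv}\ge1$, there is a randomized algorithm with expected polynomial running time that either correctly reports infeasibility or finds a schedule that obeys all precedence constraints and delays and has
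\[
x_v-x_u\le O(\log^2 n)\cdot b_{uv}+O(\log n)\cdot c\qquad\text{for all }(u,v)\in A .
\]
\end{theorem}

\subsection{Our Techniques}

Our starting point is the algorithm of Davies, Kulkarni, Rothvoss, Tarnawski and Zhang~\cite{DKRTZ20} for makespan minimization with communication delays. From a Sherali--Adams lift they extract a time $C_v$ for each job and a function $d$ with three properties:
\begin{enumerate}
\item[(i)] $d$ is a semimetric.
\item[(ii)] $C_u+d(u,v)\le C_v$ whenever $u$ must precede $v$.
\item[(iii)] Balls of $d$ contain few jobs.
\end{enumerate}
They conclude from (ii) that dependent jobs with nearly equal times are close, so that a low-diameter clustering tends to keep them together. In this way a tool for undirected metric spaces handles a directed constraint.

In their work, $d(u,v)$ stands for the probability that two jobs do not share a machine and an interval. We let it stand for the expected \emph{time difference} $\E|x_u-x_v|$. Properties (i) and (ii) remain true, and (iii) now holds at every scale: a ball of radius $r\ge1$ contains $O(mr)$ jobs. The times $C_v$ alone are of little use, since a large part of the instance may share one value. But (ii) gives us room to perturb them. If $|\sigma(u)-\sigma(v)|\le L\cdot d(u,v)$ for all $u,v$, then
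\[
f(v):=2L\cdot C_v+\sigma(v)
\]
is increasing along every arc, \emph{whatever $\sigma$ is}. More generally, $d(u,v)+C_v-C_u$ is twice the expected positive part of $x_v-x_u$, and so $f$ inherits every one-sided bound on that difference. It remains to find a Lipschitz function $\sigma$ that spreads out an \emph{arbitrary} given assignment of times.

To this end we cluster $(J,d)$ at each scale $r=2,4,8,\dots$ and move every cluster by up to $2r$ time slots, with the movement fading out towards the cluster boundary. The fading is steep where balls grow quickly. Since growth ratios telescope over the scales, the total Lipschitz constant is $L=O(\log n)$.

We choose the movements from the largest scale down and track the load that each slot would have if the remaining movements were random. A cluster of scale $r$ has $O(mr)$ jobs, and the smaller scales smear each of them over about $r$ slots. So a cluster contributes a smooth function of size $O(m)$ to the load. A Beck--Fiala argument then fixes all movements of one scale while raising each load by only $O(m)$. In the end every slot holds $O(m\log n)$ jobs, which accounts for the second logarithm. Jobs near cluster boundaries are smeared less. We give them larger weights and use a clustering whose boundaries are light \emph{in every ball}.

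The rounding only needs the constraints to hold in expectation. For Theorem~\ref{thm:density} it therefore suffices to construct a random ordering in which each arc is short on average.

\subsection{History of the Problem}

\paragraph{Approximation algorithms.}
Karpinski, Wirtgen and Zelikovsky~\cite{KWZ97} gave constant ratios for dense graphs and digraphs. Jain et al.~\cite{JKLSS19} studied exponential-time algorithms for \textsc{Digraph Bandwidth}. For the \emph{sum} of the arc lengths in a topological ordering, spreading metrics give a ratio of $O(\log n)$~\cite{ENRS00,RR04}. Such bounds say nothing about the longest arc.

\paragraph{Hardness.}
Bodlaender and Mallem~\cite{BM26} recently showed that \textsc{Directed Bandwidth}, parameterized by its value, is XNLP-complete on directed trees. Undirected bandwidth is NP-hard to approximate within any constant~\cite{DFU11}. It is the special case of \textsc{Digraph Bandwidth} in which all arcs come in opposite pairs, so this hardness is inherited.

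\paragraph{The undirected problem.}
Feige~\cite{Fei00} proved that bandwidth exceeds local density by at most a polylogarithmic factor, later improved to $O(\log^{3.5}n)$~\cite{KLMN05}. A factor of $\Omega(\log n)$ is necessary~\cite{Chv80}. Semidefinite programming~\cite{BKRV00} led to the ratio $O(\log^3n\sqrt{\log\log n})$~\cite{DV01}; see also~\cite{Lee09}. Our subject is one-sided constraints, to which these algorithms do not apply.

\paragraph{Sources of our tools.}
Writing a directed distance as a semimetric plus a potential difference also underlies the directed cut algorithms of~\cite{ACMM05}. Multiplying the distance to a cluster boundary by a random coefficient is due to Rao~\cite{Rao99}. Local growth ratios come from~\cite{FRT04,KLMN05,MN07}, and scaling by them from~\cite{ABN11}. Our clustering is a form of region growing~\cite{LR99,GVY96}; other forms have been designed for cutwidth and pathwidth~\cite{BKS24,Ana26}.

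\section{Preliminaries}

Throughout, $n\ge2$, $h:=\lceil\log_2 n\rceil$ and $a^+:=\max\{a,0\}$.

\subsection{Rounding Smooth Functions}

We need the following version of the theorems of Beck and Fiala~\cite{BF81} and Karp et al.~\cite{KLRTVV87}.

\begin{lemma}\label{lem:bf}
Let $F_1,\dots,F_k$ be finite families of vectors of $\ell_1$-norm at most $\beta$, where $\beta>0$, and let $\mu_i$ be a distribution on $F_i$. In polynomial time one can choose $a_i\in F_i$ with
$\|\sum_i(a_i-\E_{a\sim\mu_i}[a])\|_\infty\le2\beta$.
\end{lemma}
\begin{proof}
Start with the variables $\xi_{i,a}:=\mu_i(a)$ and suppose that $p>0$ of them are currently fractional. Call a coordinate $j$ \emph{large} if $\sum|a_j|>2\beta$, where the sum runs over the fractional variables. Fewer than $p/2$ coordinates are large, and at most $p/2$ families contain a fractional variable.

Keep the integral variables fixed. Move to a vertex of the polytope given by $0\le\xi\le1$, the equations $\sum_a\xi_{i,a}=1$, and the current values of $\sum_{i,a}\xi_{i,a}a_j$ for large $j$. Fewer than $p$ equations involve the free variables, so one more variable becomes integral. Repeat. A coordinate is preserved as long as it is large, and afterwards it changes by at most $2\beta$ in total.
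\end{proof}

For a finitely supported $f:\Z\to\R$, write $f''(y):=f(y-1)-2f(y)+f(y+1)$. For a power of two $r$, define the norm
\[
\|f\|_{(r)}:=\sum_{y\in r\Z}|f(y)|+r\,\|f''\|_1 .
\]

\begin{lemma}\label{lem:smooth}
Let $F_1,\dots,F_k$ be finite families of functions with $\|f\|_{(r)}\le\beta$, and let $\mu_i$ be a distribution on $F_i$. In time polynomial in $r$ and the input size one can choose $f_i\in F_i$ with
$\|\sum_i(f_i-\E_{f\sim\mu_i}[f])\|_\infty\le8\beta$.
\end{lemma}
\begin{proof}
We use a rescaled Faber--Schauder expansion. Put $Tf(y):=f(y)$ for $y\in r\Z$. Every other integer $y$ is an odd multiple of $q=r/2^{i+1}$ for a unique $0\le i<\log_2r$, and we put
\[
Tf(y):=\Big(\frac32\Big)^{i}\Big(f(y)-\frac{f(y-q)+f(y+q)}2\Big)
=-\frac12\Big(\frac32\Big)^{i}\sum_{|j|<q}(q-|j|)\,f''(y+j).
\]
For fixed $i$, the windows $\{y+j:|j|<q\}$ are disjoint. These entries therefore contribute at most $\frac r4(\frac34)^i\|f''\|_1$ to $\|Tf\|_1$. Summing over $i$ gives $\|Tf\|_1\le\|f\|_{(r)}$.

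Conversely, the maximum of $|f|$ on $(r/2^{i+1})\Z$ exceeds its maximum on $(r/2^i)\Z$ by at most $(\frac23)^i\|Tf\|_\infty$. Hence $\|f\|_\infty\le4\|Tf\|_\infty$. As $T$ is linear, the claim follows by applying Lemma~\ref{lem:bf} to the vectors $Tf$.
\end{proof}

\subsection{Semimetric Spaces}

A \emph{semimetric} on $V$ is a symmetric function $d\ge0$ that vanishes on the diagonal and obeys the triangle inequality. We write $N(v,r):=\{u:d(u,v)\le r\}$, and $W(U):=\sum_{u\in U}W(u)$ for a weight function $W$. The \emph{local growth} at $v$ is
\[
\gamma_r(v):=2+\log_2\frac{|N(v,4r)|}{|N(v,r/4)|}.
\]
The following clustering is analyzed in the Appendix. The value $\varphi(v)$ measures how deep $v$ lies inside its cluster.

\begin{theorem}\label{thm:cluster}
Given a finite semimetric space $(V,d)$, weights $W:V\to\R_{>0}$ and $r>0$, one can compute in polynomial time a partition of $V$ into clusters and a function $\varphi:V\to[0,1]$ such that:
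\begin{enumerate}
\item[(a)] Every cluster is contained in a ball of radius $r$.
\item[(b)] Let $u,v\in V$ and $\eta:=192\,(\gamma_r(u)+\gamma_r(v))\,d(u,v)/r$. If $u$ and $v$ share a cluster, then $|\varphi(u)-\varphi(v)|\le\eta$. Otherwise $\varphi(u)+\varphi(v)\le\eta$.
\item[(c)] For all $y\in V$ and $R\ge0$ we have $W(\{v\in N(y,R):\varphi(v)<1\})\le\frac1{24}W(N(y,R+2r))$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:delays} we also use the clustering of Calinescu, Karloff and Rabani, in the form proved in the appendix of~\cite{DKRTZ20}.

\begin{theorem}[\cite{CKR04,DKRTZ20}]\label{thm:ckr}
Given a semimetric space with at most $n$ points and $\Delta>0$, one can sample in polynomial time a partition into clusters of diameter at most $\Delta$ such that any fixed set $U$ meets more than one cluster with probability at most $4(1+\ln n)\,\mathrm{diam}(U)/\Delta$.
\end{theorem}

\section{An Approximation for Scheduling with Time Lags}\label{sec:lags}

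In this section we prove Theorem~\ref{thm:lags}. We fix the parameters
\[
L:=4608\,h\qquad\text{and}\qquad M:=1548\,h,
\]
and we do not try to optimize the constants.

\subsection{The Linear Program}

The inequalities that we need could be read off a constant-round lift of the time-indexed LP, as in~\cite{DKRTZ20}. It is shorter to impose them directly. Let $Q$ be the set of pairs $(C,d)$, where $C\in\R^J$ and $d$ is a semimetric on $J$, that satisfy
\begin{align}
\sum_{u\in S}d(u,v)&\ge\frac{|S|\,(|S|-2m)}{4m}&&\forall v\in J,\ S\subseteq J,\label{lp:spread}\\
C_v-C_u&\le b_{uv}&&\forall(u,v)\in A,\label{lp:mean}\\
d(u,v)+C_v-C_u&\le2b_{uv}^+&&\forall(u,v)\in A.\label{lp:pos}
\end{align}
For a precedence constraint, \eqref{lp:pos} is property (ii) from the introduction. To separate over \eqref{lp:spread}, it suffices to test, for each $v$ and each size, the set of jobs nearest to $v$. So in polynomial time we can find a point in $Q$ or decide that there is none. The goal of this section is the following rounding result.

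\begin{theorem}\label{thm:round}
Given $(C,d)\in Q$ and $\varepsilon\in(0,1]$, one can compute in deterministic polynomial time a positive integer $s=O(\varepsilon^{-1}\log^2n)$ and a schedule with $x_v-x_u\le s(b_{uv}+\varepsilon|b_{uv}|)$ for all $(u,v)\in A$.
\end{theorem}

We first check that $Q$ is a relaxation, even of the problem of meeting the lags on average.

\begin{lemma}\label{lem:valid}
Let $X$ be a random schedule with finite support such that $\E[X_v-X_u]\le b_{uv}$ and $\E[(X_v-X_u)^+]\le b_{uv}^+$ for all $(u,v)\in A$. Then $C_v:=\E[X_v]$ and $d(u,v):=\E|X_u-X_v|$ define a point of $Q$.
\end{lemma}
\begin{proof}
Clearly $d$ is a semimetric and \eqref{lp:mean} holds. The identity $|a|+a=2a^+$ gives \eqref{lp:pos}. In any schedule, at most $m(2\delta+1)$ jobs lie within $\delta$ slots of $v$. So the $i$-th nearest job of $S$ is at least $(i-m)/(2m)$ slots away from $v$. Summing over $i=1,\dots,|S|$ and taking expectations gives \eqref{lp:spread}.
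\end{proof}

\begin{lemma}\label{lem:balls}
If $(C,d)\in Q$, then $|N(v,r)|\le6mr$ for all $v\in J$ and $r\ge1$.
\end{lemma}
\begin{proof}
For $S=N(v,r)$, constraint \eqref{lp:spread} gives $r\ge(|S|-2m)/(4m)$.
\end{proof}

The next lemma is the only place in this section where the direction of the constraints matters. It says that after scaling the LP times, every Lipschitz perturbation is harmless.

\begin{lemma}\label{lem:perturb}
Let $(C,d)\in Q$ and $\lambda\ge L$. Suppose that $\sigma:J\to\Z$ satisfies $|\sigma(u)-\sigma(v)|\le L\,d(u,v)+h$ for all $u,v$, and put $f(v):=\lfloor\lambda C_v\rfloor+\sigma(v)$. Then
\begin{align}
f(v)-f(u)&\le\lambda(C_v-C_u)+L\,d(u,v)+h+1&&\forall u,v\in J,\label{eq:allpairs}\\
f(v)-f(u)+1&\le\lambda b_{uv}+2L|b_{uv}|&&\forall(u,v)\in A.\label{eq:arcs}
\end{align}
\end{lemma}
\begin{proof}
Inequality \eqref{eq:allpairs} is immediate. For $(u,v)\in A$, constraints \eqref{lp:mean} and \eqref{lp:pos} give
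\begin{align*}
\lambda(C_v-C_u)+L\,d(u,v)&=(\lambda-L)(C_v-C_u)+L\big(d(u,v)+C_v-C_u\big)\\
&\le(\lambda-L)b_{uv}+2Lb_{uv}^+=\lambda b_{uv}+L|b_{uv}|.
\end{align*}
Now \eqref{eq:arcs} follows from $h+2\le L\le L|b_{uv}|$.
\end{proof}

\subsection{Spreading Out the Jobs}

We now construct the perturbation. It is important that the initial times $z$ in the following lemma are arbitrary.

\begin{lemma}\label{lem:spread}
Let $(J,d)$ be a semimetric space on $n$ points with $|N(v,r)|\le Dr$ for all $v\in J$ and $r\ge1$, and let $z:J\to\Z$. In deterministic polynomial time one can find $\sigma:J\to\Z$ such that
\begin{enumerate}
\item[(A)] $|\sigma(u)-\sigma(v)|\le L\,d(u,v)+h$ for all $u,v\in J$, and
\item[(B)] the function $z+\sigma$ takes each value at most $258\,Dh$ times.
\end{enumerate}
\end{lemma}

Since $D\ge1$, replacing $d$ by $\min\{d,n\}$ preserves the hypothesis, and it only strengthens (A). We may therefore assume that $J=N(v,2^h)$ for every $v$. Let $\tau_k$ be the distribution of the sum of two independent uniform elements of $\{0,\dots,2^k-1\}$. In particular, $\tau_0$ is the point mass at $0$. The algorithm is as follows.

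\algbox{Spreading Out the Jobs}{
\begin{enumerate}
\item[(1)] Set $W_0(v):=1$ for all $v\in J$.
\item[(2)] FOR $k=1$ TO $h$: apply Theorem~\ref{thm:cluster} with radius $2^k$ and weights $W_{k-1}$ to obtain a partition $\mathcal P_k$ and a function $\varphi_k$. Set $W_k(v):=1$ if $\varphi_k(v)=1$, and $W_k(v):=4W_{k-1}(v)$ otherwise.
\item[(3)] FOR $k=h$ DOWN TO $1$: use Lemma~\ref{lem:onescale} to choose an integer $g_U\in[0,2^{k+1}-2]$ for each $U\in\mathcal P_k$. Set $\sigma_k(v):=\lfloor g_U\,\varphi_k(v)\rfloor$ for $v\in U$.
\item[(4)] Return $\sigma:=\sigma_1+\dots+\sigma_h$.
\end{enumerate}}

Let $p_k(v)$ be the largest $p\in\{1,\dots,k\}$ with $\varphi_p(v)=1$, and let $p_k(v):=0$ if there is none. Then $W_k(v)=4^{k-p_k(v)}$. We first show that these weights grow no faster than the number of jobs.

\begin{lemma}\label{lem:weights}
For $0\le k\le h$, $y\in J$ and $R\ge2^k$ we have $W_k(N(y,R))\le2DR$.
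\end{lemma}
\begin{proof}
For $k=0$ this follows from the hypothesis. For $k\ge1$, we use Theorem~\ref{thm:cluster}(c), the inequality $R+2^{k+1}\le3R$ and induction:
\[
W_k(N(y,R))\le|N(y,R)|+\tfrac4{24}\,W_{k-1}(N(y,3R))\le DR+\tfrac16\cdot6DR.\qedhere
\]
\end{proof}

Let $K_{k,v}:\Z\to[0,1]$ be the probability mass function of $\sum_{j=1}^k\lfloor g_j\varphi_j(v)\rfloor$, where the $g_j\sim\tau_j$ are independent. It describes the movement of $v$ if the scales $1,\dots,k$ are left to chance, and it can be computed by $k$ convolutions.

\begin{lemma}\label{lem:kernel}
Let $r=2^k$. Every integer translate $K$ of $K_{k,v}$ satisfies $\|K\|_\infty\le W_k(v)/r$ and $\|K\|_{(r)}\le8W_k(v)/r$.
\end{lemma}
\begin{proof}
Let $p=p_k(v)$. Then $K$ is the convolution of $\tau_p$ with another distribution. The distribution $\tau_p$ is itself the convolution of two uniform distributions on $2^p$ consecutive integers. Hence $\|K\|_\infty\le2^{-p}$ and $\|K''\|_1\le4\cdot4^{-p}$. As $2^p\le r$, we have $2^{-p}\le r4^{-p}=W_k(v)/r$.

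The support of $K$ lies within $4r$ consecutive integers, so it contains at most four multiples of $r$. Thus $\|K\|_{(r)}\le4\cdot2^{-p}+4r4^{-p}\le8W_k(v)/r$.
\end{proof}

Once the scales above $k$ are fixed, put $z_k:=z+\sum_{j>k}\sigma_j$ and define the \emph{expected load} of slot $y$ as
\[
\Lambda_k(y):=\sum_{v\in J}K_{k,v}(y-z_k(v)).
\]
Fixing one more scale increases it only by an additive term.

\begin{lemma}\label{lem:onescale}
For $1\le k\le h$, the integers $g_U$, $U\in\mathcal P_k$, can be chosen in polynomial time so that $\Lambda_{k-1}(y)\le\Lambda_k(y)+256D$ for all $y\in\Z$.
\end{lemma}
\begin{proof}
For $U\in\mathcal P_k$ and $g$ in the support of $\tau_k$, let
\[
f_{U,g}(y):=\sum_{v\in U}K_{k-1,v}\big(y-z_k(v)-\lfloor g\varphi_k(v)\rfloor\big).
\]
By definition, $\Lambda_k=\sum_U\E_{g\sim\tau_k}[f_{U,g}]$ and $\Lambda_{k-1}=\sum_Uf_{U,g_U}$. Let $r=2^{k-1}$. The cluster $U$ lies in a ball of radius $2r$, so Lemmas~\ref{lem:kernel} and~\ref{lem:weights} give
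\[
\|f_{U,g}\|_{(r)}\le8W_{k-1}(U)/r\le32D .
\]
Apply Lemma~\ref{lem:smooth} with $\beta=32D$. There are $O(n)$ choices of $g$ for each cluster, and each $f_{U,g}$ has support of size $O(n^2)$, so the running time is polynomial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
By Lemmas~\ref{lem:kernel} and~\ref{lem:weights}, we have $\Lambda_h(y)\le W_h(J)/2^h\le2D$. Lemma~\ref{lem:onescale} then gives $\Lambda_0(y)\le2D+256Dh\le258Dh$. Since $K_{0,v}$ is the point mass at $0$, the value $\Lambda_0(y)$ is the number of jobs with $z(v)+\sigma(v)=y$. This proves (B).

For (A), recall that $0\le g_U\le2\cdot2^k$ at scale $k$. In both cases of Theorem~\ref{thm:cluster}(b) we obtain
\[
|\sigma_k(u)-\sigma_k(v)|\le384\,\big(\gamma_{2^k}(u)+\gamma_{2^k}(v)\big)\,d(u,v)+1 .
\]
The growth ratios telescope, so $\sum_{k=1}^h\gamma_{2^k}(v)\le2h+4\log_2n\le6h$ for every $v$. Summing over $k$ yields (A), because $384\cdot12h=L$.
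\end{proof}

\subsection{The Complete Algorithm}

\algbox{The Complete Algorithm}{
\begin{enumerate}
\item[(1)] Find $(C,d)\in Q$, or report infeasibility if $Q=\emptyset$. Set $\lambda:=\lceil2L/\varepsilon\rceil$.
\item[(2)] Apply Lemma~\ref{lem:spread} with $D:=6m$ and $z(v):=\lfloor\lambda C_v\rfloor$. Set $f:=z+\sigma$.
\item[(3)] For each value $y$ of $f$, distribute the jobs with $f(v)=y$ over the slots $My,\dots,My+M-1$, using each slot at most $m$ times.
\end{enumerate}}

\begin{proof}[Proof of Theorems~\ref{thm:round} and~\ref{thm:lags}]
Step (2) is justified by Lemma~\ref{lem:balls}. Each value of $f$ is taken at most $258\cdot6m\cdot h=Mm$ times, so step (3) is possible. Put $s:=M\lambda=O(\varepsilon^{-1}\log^2n)$. For $(u,v)\in A$, inequality \eqref{eq:arcs} gives
\[
x_v-x_u\le M\big(f(v)-f(u)+1\big)\le M\big(\lambda b_{uv}+2L|b_{uv}|\big)\le s\big(b_{uv}+\varepsilon|b_{uv}|\big).
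\]
This proves Theorem~\ref{thm:round}. If $Q=\emptyset$, then the instance is infeasible by Lemma~\ref{lem:valid}, and Theorem~\ref{thm:lags} follows.
\end{proof}

\section{Reductions}\label{sec:reductions}

We treat the two bandwidth problems together. Let $H=(V,A)$ be a loopless digraph with arc lengths $\ell_{uv}\in\{0,1\}$ and no cycle of length $0$. Let $\bw(H)$ be the least $B\ge0$ for which some ordering $\pi$ satisfies
\begin{equation}\label{eq:bw}
\pi(v)-\pi(u)\le B\,\ell_{uv}\qquad\forall(u,v)\in A.
\end{equation}
For \textsc{Digraph Bandwidth}, give every arc length $1$. For \textsc{Directed Bandwidth}, give every arc length $1$ and add its reverse with length $0$. If $H$ is acyclic, then a reversed topological ordering shows $\bw(H)=0$. From now on we assume that $H$ has a cycle, so that $\bw(H)\in\{1,\dots,n-1\}$.

For $B\ge1$, let $Q(H,B)$ be the LP of the single-machine instance with $b_{uv}=B$ on arcs of length $1$ and $b_{uv}=-1$ on arcs of length $0$.

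\begin{lemma}\label{lem:order}
From a point of $Q(H,B)$ one can compute in polynomial time an ordering that satisfies \eqref{eq:bw} with $O(\log^2n)\cdot B$ in place of $B$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:round} with $\varepsilon=\frac12$. The schedule $x$ is injective. It has $x_v<x_u$ on arcs of length $0$, and $x_v-x_u\le\frac32sB$ on arcs of length $1$. Sort the vertices by $x$. This preserves the sign of each difference and does not increase its absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Find the least integer $B\ge1$ with $Q(H,B)\ne\emptyset$. Lemma~\ref{lem:valid}, applied to an optimal ordering, shows that $B\le\bw(H)$. Now use Lemma~\ref{lem:order}.
\end{proof}

Next we show that Theorem~\ref{thm:lags} has no analogue for $\varepsilon=0$.

\begin{proposition}\label{prop:hard}
Fix $0<\delta<\frac12$. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm finds, for every feasible single-machine instance, a positive integer $s\le n^{1/2-\delta}$ and a schedule with $x_v-x_u\le s\,b_{uv}$ for all $(u,v)\in A$.
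\end{proposition}
\begin{proof}
Take a graph with $\nu$ vertices and edges $e_1,\dots,e_q$, and an integer $k\le\nu$. Create a job $o$, and a job $(v,i)$ for each endpoint $v$ of each edge $e_i$. Then $n=2q+1\le\nu^2$. Impose the lags
\[
ki+1\le x_{(v,i)}-x_o\le ki+k\qquad\text{and}\qquad x_{(v,i)}-x_{(v,i')}=k(i-i')\quad(i\ne i').
\]
A proper coloring $\kappa$ with colors $1,\dots,k$ gives the feasible schedule $x_o=0$, $x_{(v,i)}=ki+\kappa(v)$.

Conversely, suppose that a schedule meets all lags multiplied by $s$. Then $x_{(v,i)}-x_o-ski$ is an integer in $[s,sk]$ that depends only on $v$. It differs for the two endpoints of $e_i$, so it defines a proper coloring with at most $sk$ colors. Trying all $k$ would approximate the chromatic number within $\nu^{1-2\delta}$, which is NP-hard~\cite{Zuc07}.
\end{proof}

\section{Bandwidth and Round-Trip Density}

Let $H$ be as in Section~\ref{sec:reductions}. Let $\rho(u,v)\in\Z_{\ge0}\cup\{\infty\}$ be its shortest-path distance, and define $\rd(H)$ by \eqref{eq:rd}. For the digraph $H$ built from an acyclic digraph $G$, this equals $\rd(G)$. A cycle of length $q\ge1$ has at least $\max\{q,2\}$ vertices, so $\rd(H)\ge\frac12$.

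We first find orderings that are good for a weighted sum of the arcs. The argument adapts the level cuts of Rao and Richa~\cite{RR04} to one-sided costs.

\begin{lemma}\label{lem:average}
Let $w:A\to\R_{\ge0}$ and $\vol:=\sum_{(u,v)\in A}w_{uv}\ell_{uv}$. There is an ordering $\pi$ with
\[
\sum_{(u,v)\in A}w_{uv}\,(\pi(v)-\pi(u))^+\le40h\cdot\rd(H)\cdot\vol .
\]
\end{lemma}
\begin{proof}
Write $D:=\rd(H)$. We recursively split sets $S\subseteq V$ with $|S|\ge2$, and each set occupies consecutive positions. An arc is paid for in the split that separates its endpoints. All distances refer to $H$.

Fix any vertex of $S$. By \eqref{eq:rd}, some other vertex of $S$ is at round-trip distance at least $(|S|-1)/D\ge|S|/(2D)$ from it. Hence there are $a,a'\in S$ with
\[
\rho(a,a')\ge R:=\lceil|S|/(4D)\rceil,
\]
and $R\le n$. For $t\in\{0,\dots,R-1\}$, let $A_t$ be the set of arcs $(u,v)$ inside $S$ with $\rho(a,u)\le t<\rho(a,v)$. Such an arc has length $1$, and $\rho(a,u)=t$ and $\rho(a,v)=t+1$. In particular, the sets $A_t$ are disjoint.

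Given a nonempty set $T\subseteq\{0,\dots,R-1\}$, sort $S$ by $\rho(a,\cdot)$ and cut it between the levels $t$ and $t+1$ for each $t\in T$. Place the parts from left to right and recurse on them. The split is proper because it separates $a$ from $a'$. An arc between different parts either points left and costs nothing, or lies in $A_t$ for some $t\in T$ and joins the two parts next to that cut. Each part is next to at most two cuts. So the split costs at most
\[
2|S|\max_{t\in T}w(A_t)\le8DR\max_{t\in T}w(A_t).
\]
We choose $T$ as follows.
\begin{itemize}
\item \textbf{Case 1: $w(A_t)\le\vol/(nR)$ for some $t$.} Take $T=\{t\}$. The split costs at most $8D\,\vol/n$. There are fewer than $n$ splits, so all splits of this kind together cost at most $8D\,\vol$.
\item \textbf{Case 2: otherwise.} All weights $w(A_t)$ lie in $(\vol/n^2,\vol]$, which is covered by $2h$ intervals of the form $(\theta,2\theta]$. Let $T$ consist of the levels in the most popular interval. Then $|T|\ge R/(2h)$, and the split costs at most $32Dh\sum_{t\in T}w(A_t)$. The arcs in this sum have length $1$ and do not occur in any later split. So all splits of this kind together cost at most $32Dh\,\vol$.\qedhere
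\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We prove the statement for every $H$ as above. An ordering that satisfies \eqref{eq:bw} has $|\pi(u)-\pi(v)|\le B(\rho(u,v)+\rho(v,u))$ whenever the round trip is finite. So a round-trip ball of radius $R$ has at most $2BR+1$ vertices, and $\rd(H)\le2\bw(H)$.

For the upper bound, let $B:=40h\cdot\rd(H)\ge1$. We claim that there is a random ordering $X$ with $\E[(X_v-X_u)^+]\le B\ell_{uv}$ for all arcs. Otherwise, the point $B\ell$ lies outside the polyhedron
\[
\mathrm{conv}\big\{\big((\pi(v)-\pi(u))^+\big)_{(u,v)\in A}:\pi\text{ an ordering}\big\}+\R^A_{\ge0}.
\]
A separating hyperplane has a nonnegative normal vector $w$, which contradicts Lemma~\ref{lem:average}.

On arcs of length $0$, the claim forces $X_v-X_u\le-1$ with probability $1$. Hence Lemma~\ref{lem:valid} shows that $Q(H,B)\neq\emptyset$, and Lemma~\ref{lem:order} gives $\bw(H)\le O(\log^3n)\cdot\rd(H)$.
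\end{proof}

\section{Time Lags with Communication Delays}\label{sec:delays}

We now prove Theorem~\ref{thm:delays}. The perturbed times $f$ are stretched by a factor of order $\log n$. This is exactly the room that the batch procedure of~\cite{DKRTZ20} needs, so the two roundings can be combined without losing another logarithm.

\subsection{The Linear Program}

Take the LP $Q$ for the given maximum lags, together with the lag $x_u-x_v\le-1$ for every pair $u\prec v$. Here $\prec$ is transitively closed. Add a second semimetric $e:J\times J\to[0,1]$, which plays the role of the distance in~\cite{DKRTZ20}, and the constraints
\begin{equation}\label{lp:e}
\sum_{u\in J}(1-e(u,v))\le c\quad\forall v\in J,\qquad\qquad C_u+c\cdot e(u,v)\le C_v\quad\forall u\prec v .
\end{equation}
This is a relaxation. Given a feasible schedule, put $e(u,v):=\min\{1,|x_u-x_v|/c\}$ for jobs on the same machine, and $e(u,v):=1$ otherwise. This is a semimetric. The first constraint in \eqref{lp:e} holds because $\sum_{|i|<c}(1-|i|/c)=c$, and the second holds by the definition of the delays. If the LP has no solution, we report infeasibility.

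\subsection{The Rounding Algorithm}

Compute $f$ as in Section~\ref{sec:lags}, using $\lambda:=4L$. For $a\in\Z$, define the batch $J_a:=\{v:ac\le f(v)<(a+1)c\}$. Then $|J_a|\le Mmc$.

\begin{lemma}\label{lem:close}
If $u\prec v$, then $f(u)<f(v)$. If moreover $u$ and $v$ lie in the same batch, then $e(u,v)\le1/(2L)$.
\end{lemma}
\begin{proof}
Let $\theta:=C_v-C_u$. Constraints \eqref{lp:mean} and \eqref{lp:pos} give $\theta\ge1$ and $d(u,v)\le\theta$. By \eqref{eq:allpairs} with $u$ and $v$ exchanged,
\[
f(v)-f(u)\ge3L\theta-h-1\ge2L\theta>0 .
\]
By \eqref{lp:e}, we have $2L\theta\ge2Lc\cdot e(u,v)$. Within a batch, $f(v)-f(u)<c$.
\end{proof}

Let $\Gamma:=M+3(h+1)$. Each nonempty batch $J_a$ is scheduled from slot $a\Gamma c$ onward, by the following procedure from~\cite{DKRTZ20}.

\algbox{Scheduling a Batch}{
Repeat $h+1$ times:
\begin{enumerate}
\item[(1)] Cluster the unscheduled jobs of $J_a$ by Theorem~\ref{thm:ckr}, using $e$ and $\Delta=\frac12$.
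\item[(2)] In each cluster, keep the jobs whose unscheduled predecessors in $J_a$ all lie in that cluster.
\item[(3)] Go through the clusters, and run the kept jobs of each one in topological order on the machine that is least loaded in this round. When all machines are done, wait for $c$ slots.
\end{enumerate}
If some job of $J_a$ is still unscheduled, discard the attempt and start again.}

\begin{proof}[Proof of Theorem~\ref{thm:delays}]
By Lemma~\ref{lem:close}, a job and its predecessors in $J_a$ form a set of $e$-diameter at most $1/L$. So in each round, an unscheduled job fails to be kept with probability at most $8(1+\ln n)/L\le\frac12$. An attempt therefore fails with probability at most $n2^{-(h+1)}\le\frac12$, and the expected running time is polynomial.

By \eqref{lp:e}, a cluster of diameter at most $\frac12$ has at most $2c$ jobs. A round that schedules $n'$ jobs thus takes at most $n'/m+3c$ slots. The whole batch takes at most $Mc+3c(h+1)=\Gamma c$ slots, so different batches do not overlap.

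Let $u\prec v$. By Lemma~\ref{lem:close}, the batch of $u$ is not later than that of $v$. Suppose that $u$ lies in the same batch and is still unscheduled at the start of the round in which $v$ is kept. Then $u$ lies in the cluster of $v$, and by transitivity it is kept as well. So $u$ runs either before $v$ on the same machine or in an earlier round. In the latter case, at least $c$ idle slots separate the two jobs. Hence all precedence constraints and delays are obeyed.

Finally, for a maximum lag $b_{uv}$, inequality \eqref{eq:arcs} gives $f(v)-f(u)\le6Lb_{uv}$. The batch index of $v$ exceeds that of $u$ by at most $6Lb_{uv}/c+1$. Therefore $x_v-x_u\le6L\Gamma\,b_{uv}+2\Gamma c$.
\end{proof}

\section*{Discussion and Open Problems}

We have shown that one-sided constraints on an ordering can be rounded through a symmetric distance and a potential, with a polylogarithmic loss on every constraint at once. We do not know the best possible exponents in Theorems~\ref{thm:main} and~\ref{thm:density}. Our results are also limited to unit jobs. A long non-preemptive job cannot be placed between the endpoints of a short maximum lag, and a bound on the load does not enforce this. It would be interesting to know whether Theorem~\ref{thm:lags} extends to arbitrary processing times.

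\appendix
\section*{Appendix: The analysis of the clustering}

We prove Theorem~\ref{thm:cluster}. Start with $U_1:=V$, and perform the following steps for $j=1,2,\dots$ as long as $U_j\neq\emptyset$.

\algbox{Carving One Cluster}{
\begin{enumerate}
\item[(1)] Choose $x_j\in U_j$ with $|N(x_j,r/4)|$ maximal. Set
\[
\chi_j:=\frac{|N(x_j,3r)|}{|N(x_j,r/4)|},\qquad q_j:=48\lceil\log_2(2\chi_j)\rceil,\qquad\delta_j:=\frac r{4q_j}.
\]
\item[(2)] For $a=0,\dots,q_j$, let $m_a:=W(U_j\cap N(x_j,r/2+2a\delta_j))+W(N(x_j,r))/\chi_j$. Choose $a\in\{1,\dots,q_j\}$ with $m_a\le(1+\frac1{48})m_{a-1}$.
\item[(3)] Set $t_j:=r/2+(2a-1)\delta_j$, $V_j:=U_j\cap N(x_j,t_j)$ and $U_{j+1}:=U_j\setminus V_j$.
\end{enumerate}}

The index in step (2) exists, since $m_{q_j}\le(1+\chi_j)m_0$ while $(1+\frac1{48})^{q_j}\ge2\chi_j\ge1+\chi_j$. We have $r/2<t_j$ and $t_j+\delta_j\le r$, which proves (a). Let $\psi_j(v)$ be the number $(t_j-d(v,x_j))/\delta_j$, truncated to the interval $[-1,1]$. For $v\in V_i$ define
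\[
\varphi(v):=\min_{j\le i}|\psi_j(v)|.
\]

\begin{proof}[Proof of Theorem~\ref{thm:cluster}(b)]
We claim that $|\psi_j(u)-\psi_j(v)|\le\eta$ whenever $u,v\in U_j$. If both points are farther than $r$ from $x_j$, then both values are $-1$. Otherwise, say $d(u,x_j)\le r$. Then $N(x_j,3r)\subseteq N(u,4r)$, and $|N(x_j,r/4)|\ge|N(u,r/4)|$ by the choice of $x_j$. Hence $q_j\le48\gamma_r(u)$. The Lipschitz constant of $\psi_j$ is at most $1/\delta_j\le192\gamma_r(u)/r$, and the claim follows.

If $u,v\in V_i$, the claim applies to all $j\le i$ and gives $|\varphi(u)-\varphi(v)|\le\eta$. If $u\in V_i$ and $v$ lies in a later cluster, then $\psi_i(u)\ge0>\psi_i(v)$. So $\varphi(u)+\varphi(v)\le\psi_i(u)-\psi_i(v)\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}(c)]
Let $Z_j:=\{v\in U_j:|d(v,x_j)-t_j|<\delta_j\}$. Every $v$ with $\varphi(v)<1$ belongs to some $Z_j$. By step (2),
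\begin{equation}\label{eq:shell}
W(Z_j)\le m_a-m_{a-1}\le\frac1{48}\Big(W(V_j)+\frac{W(N(x_j,r))}{\chi_j}\Big).
\end{equation}
The centers are more than $r/2$ apart, so the balls $N(x_j,r/4)$ are disjoint. If $d(v,x_j)\le r$, then $N(x_j,r/4)\subseteq N(v,5r/4)\subseteq N(x_j,3r)$. Thus every $v\in V$ satisfies
\begin{equation}\label{eq:overlap}
\sum_{j:\,d(v,x_j)\le r}\frac1{\chi_j}\le\sum_{j:\,d(v,x_j)\le r}\frac{|N(x_j,r/4)|}{|N(v,5r/4)|}\le1 .
\end{equation}
Now sum \eqref{eq:shell} over those $j$ for which $Z_j$ meets $N(y,R)$. For each such $j$ we have $V_j\subseteq N(x_j,r)\subseteq N(y,R+2r)$. The clusters are disjoint, so the terms $W(V_j)$ add up to at most $W(N(y,R+2r))$. By \eqref{eq:overlap}, so do the terms $W(N(x_j,r))/\chi_j$. The total is at most $\frac1{24}W(N(y,R+2r))$.
\end{proof}

\end{document}
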